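\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{natbib}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\cite}{\citet}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\vect}{\operatorname{vec}}
\newcommand{\df}{\operatorname{df}}
\newcommand{\IV}{\mathrm{IV}}

\begin{document}

\title[Exact size of tests for linear constraints]{The exact size of tests for
models satisfying linear constraints with a weakly identified parameter}
\author{Claude}
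\date{Autonomous unpublished manuscript}

\begin{abstract}
Minimum divergence tests for a model defined by $l$ linear constraints with a
$d$-dimensional parameter are calibrated by the $\chi^2_{l-d}$ law. This
presupposes that the parameter is well identified. We find the exact asymptotic
size of these tests without that assumption, for all $l>d$, when the constraints
are affine in the parameter. The least favourable law is $\chi^2_l$ if $d$ is
smaller than the Radon--Hurwitz number of $l$. Otherwise it is the equal mixture
of $\chi^2_l$ and $\chi^2_{l-1}$. Hence at most half a degree of freedom can be
subtracted, whatever the number of parameters. The result holds for every smooth
divergence, and it covers the empirical likelihood, continuously updated GMM,
subvector Anderson--Rubin and Cragg--Donald tests. We then treat instrumental
variables regression with independent observations and arbitrary
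heteroskedasticity. The usual test is valid for two instruments and one
parameter. With one parameter and more instruments a small explicit correction
suffices. With many parameters and enough instruments, about half of the usual
reduction or more is lost.
\end{abstract}

\maketitle

\section{Introduction and notation}

\noindent Let $X_1,\ldots,X_n$ be independent observations with common law
$P_0$, and let $g(x,\theta)$ be a function with values in $\R^l$, where
$\theta\in\R^d$ and $l>d\geq1$. We consider the model
\begin{equation}\label{model}
\mathcal{M}:=\bigcup_{\theta\in\R^d}\mathcal{M}_\theta,\qquad
\mathcal{M}_\theta:=\Big\{Q:\ \int dQ=1,\ \int g(x,\theta)\,dQ(x)=0\Big\}.
\end{equation}
\cite{BK2008} test whether $P_0$ belongs to $\mathcal{M}$ by means of the
divergence between $\mathcal{M}$ and the empirical measure. They show that the
normalized statistic has a $\chi^2_{l-d}$ limit, which extends results of
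\cite{Hansen1982} and \cite{QL1994}. One degree of freedom is thus subtracted
for each parameter. The proof keeps $P_0$ fixed and requires the expected
Jacobian of $g$ to have rank $d$. In applications this matrix is often within
sampling error of a matrix of lower rank, and the user cannot exclude that case.

We study constraints which are affine in the parameter,
\begin{equation}\label{affine}
g(x,\theta)=G(x)\binom{1}{\theta},\qquad G(x)\in\R^{l\times(d+1)},
\end{equation}
and we address two problems.

\medskip
\textit{Problem 1}: What is the size of the test when nothing is assumed about
the identification of $\theta$? How many degrees of freedom may be subtracted?

\textit{Problem 2}: Is the answer more favourable in instrumental variables
regression with independent, heteroskedastic observations?
\medskip

\noindent Theorem \ref{main} solves Problem 1 for all $l$ and $d$. Theorems
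\ref{ivupper} and \ref{ivlower} solve Problem 2 for $l=2$, and up to a small
explicit error for $d=1$. For $d\geq2$ they give bounds which do not match.

\subsection{Statistical examples and motivations}

\begin{example}[Instrumental variables]\label{exiv}
Let $Z\in\R^l$ be a vector of instruments, and let $W\in\R^{d+1}$ contain the
response and the regressors with their signs changed. The orthogonality
condition between $Z$ and the regression error has the form (\ref{affine}) with
$G=ZW^T$.
\end{example}

\begin{example}[Clusters and panels]
If $X_i$ is a cluster of observations, or the history of one unit in a panel,
then $G$ is a sum of several matrices $ZW^T$. Its covariance matrix has no
special structure.
\end{example}

\begin{example}[Subvectors and ranks]\label{exsub}
Suppose that the parameter is $(\beta,\theta)$ and that we test $\beta=\beta_0$.
After substitution of $\beta_0$, the hypothesis is (\ref{model}) with nuisance
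parameter $\theta$. The test is then the subvector Anderson--Rubin test, in its
version for a general covariance matrix. For the $\chi^2$-divergence the
statistic is also the one used by \cite{CD1997} to test that $\E G$ has rank at
most $d$.
\end{example}

\noindent The critical value of the $\chi^2_l$ law is always valid, since the
infimum over $\theta$ is at most the value at the true parameter; see
\cite{SW2000}, and \cite{GS2005} for generalized empirical likelihood.
\cite{GKMC2012} proved that $\chi^2_{l-d}$ is valid in Example \ref{exiv} under
conditional homoskedasticity, however weak the instruments. In that case the
covariance matrix of $G$ has a Kronecker product structure. The same bound was
put forward for general covariance matrices by \cite{KM2009}. Numerical
counterexamples were given by \cite{Lee2014}, as reported in \cite{GKM2019}.
Later procedures avoid the question by using data-dependent critical values or
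several steps; see \cite{AM2016}, \cite{Andrews2017} and \cite{GKM2024}. To our
knowledge the true size has not been determined, and no bound close to
$\chi^2_{l-d}$ has been proved under arbitrary heteroskedasticity.

Likelihood ratio statistics are known to have nonstandard limits at singular
points of a model; see \cite{Drton2009}. The mixture law of Theorem \ref{main}
was obtained by \cite{DR2013} as a limit in a quadratic model with one parameter
and a vanishing Jacobian. Here it turns out to be least favourable for affine
constraints with any number of parameters, except in the dimensions singled out
by the theorem of \cite{Adams1962} on vector fields on spheres. Our proofs use
the conditioning device of \cite{Moreira2003} and \cite{Kleibergen2005}. The idea
of bounding the statistic through the geometry of the null set is due, in this
context, to \cite{AM2016}, who use its curvature.

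\subsection{Minimum divergence statistics}

Let $\varphi:\R\to[0,+\infty]$ be convex and of class $\mathcal{C}^2$ near $1$,
with $\varphi(1)=0$ and $\varphi''(1)=1$. The test statistic of \cite{BK2008} is
\begin{equation}\label{stat}
T_n^\varphi:=2\inf_{\theta\in\R^d}\ \inf\Big\{\sum_{i=1}^n\varphi(nq_i):\
\sum_{i=1}^nq_i=1,\ \sum_{i=1}^nq_i\,g(X_i,\theta)=0\Big\}.
\end{equation}
The choice $\varphi(u)=-\log u+u-1$ gives empirical likelihood, and
$\varphi(u)=2(\sqrt u-1)^2$ gives the Hellinger statistic; both are set to
$+\infty$ for $u<0$. The choice $\varphi(u)=(u-1)^2/2$ gives the continuously
updated statistic of \cite{HHY1996}.

We write $|\cdot|$ for the Euclidean norm of vectors and $\|\cdot\|$ for that of
matrices. For $\kappa>0$, let $\mathcal{P}_\kappa$ be the class of laws of the
random matrix $G$ such that
\begin{enumerate}
\item[(A.1)] $\E G\binom{1}{\theta}=0$ for some $\theta\in\R^d$;
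\item[(A.2)] $\E\|G\|^3\leq\kappa$;
\item[(A.3)] all eigenvalues of $\Cov(\vect G)$ are at least $1/\kappa$.
\end{enumerate}
No lower bound is imposed on the Jacobian. The \textit{asymptotic size} of the
test with critical value $x>0$ is
\begin{equation}\label{size}
s(x):=\sup_{\kappa>0}\ \limsup_{n\to\infty}\ \sup_{P\in\mathcal{P}_\kappa}
P\big(T_n^\varphi>x\big),
\end{equation}
and the \textit{effective number of degrees of freedom} is
$\df(l,d):=\int_0^\infty s(x)\,dx$. If $s$ were the tail of the $\chi^2_k$ law,
we would have $\df(l,d)=k$. We define $s^{\IV}$ and $\df^{\IV}$ in the same way,
keeping in (\ref{size}) only the laws for which $G=ZW^T$.

Section 2 reduces the computation of $s$ to a geometric question. Section 3
answers Problem 1, and Section 4 deals with Problem 2. Section 5 gives numerical
values and states what remains open. The proofs are collected in Section 6.

\section{Reduction to a Gaussian problem}

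\noindent Let $\mathcal{V}$ be the set of $l\times(d+1)$ matrices of rank at most
$d$. For a positive definite $\Sigma$, put
$\|X\|_\Sigma^2:=(\vect X)^T\Sigma^{-1}\vect X$. For $M\in\mathcal{V}$, define
\begin{equation*}
T(M,\Sigma):=\min_{X\in\mathcal{V}}\|Y-X\|_\Sigma^2,\qquad
\vect Y\sim\mathcal{N}(\vect M,\Sigma).
\end{equation*}
The first result is a form of a standard approximation. It requires no condition
on the rate of growth of the means.

\begin{proposition}\label{transfer}
Let $P^{(n)}$ be a sequence in $\mathcal{P}_\kappa$. Let $M_n:=\sqrt n\,\E G$
under $P^{(n)}$, and let $\Sigma_n$ be positive definite with
$\Sigma_n-\Cov(\vect G)\to0$. Then, for $x>\varepsilon>0$,
\begin{equation*}
\Pb\big(T(M_n,\Sigma_n)>x+\varepsilon\big)-o(1)\leq
P^{(n)}\big(T_n^\varphi>x\big)\leq
\Pb\big(T(M_n,\Sigma_n)>x-\varepsilon\big)+o(1).
\end{equation*}
\end{proposition}

\noindent Given $l\times l$ matrices $A=(A_1,\ldots,A_d)$ and vectors
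$D=(D_1,\ldots,D_d)$ of $\R^l$, define the closed set
\begin{equation}\label{defS}
S(A,D):=\Big\{v\in\R^l:\ b_0v+\sum_{j=1}^db_j(A_jv+D_j)=0
\ \text{ for some } b=(b_0,\ldots,b_d)\neq0\Big\}.
\end{equation}
It contains the origin. From now on $z$ denotes a standard normal vector of
$\R^l$.

\begin{proposition}\label{geometry}\
\begin{enumerate}
\item[(i)] Let $Mb=0$ with $b\neq0$, and let $\Sigma$ be positive definite. There
are matrices $A$, a standard normal vector $z$ and a random $D$, which is
independent of $z$ and has a density, such that
\[
T(M,\Sigma)\leq\dist^2\big(z,S(A,D)\big).
\]
If $\Cov(Yb',Yb)$ is symmetric for all $b'$, the $A_j$ are symmetric.
\item[(ii)] For all fixed $A$ and $D$ and all $x>0$,
\[
s(x)\geq\Pb\big(\dist^2(z,S(A,D))>x\big).
\]
If the $A_j$ are diagonal, the same lower bound holds for $s^{\IV}(x)$.
\end{enumerate}
\end{proposition}

\noindent When $A=0$ and the $D_j$ are linearly independent, $S(A,D)$ is a
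subspace of dimension $d$, and the squared distance has the $\chi^2_{l-d}$ law.
The matrices $A_j$ describe the correlation between the moment function and its
Jacobian. They bend this subspace, and the question is how thin it can become.

\section{Asymptotic size of the tests}

\subsection{Tests of the model}

Write $l=2^{4a+c}m$, with $m$ odd, $a\geq0$ and $c\in\{0,1,2,3\}$. The
\textit{Radon--Hurwitz number} of $l$ is $\rho(l):=8a+2^c$. Thus $\rho(l)=1$ for
odd $l$, while $\rho(2)=2$, $\rho(4)=4$, $\rho(8)=8$ and $\rho(16)=9$.

\begin{theorem}\label{main}
For every $\varphi$, all $l>d\geq1$ and all $x>0$,
\begin{equation}\label{exact}
s(x)=\begin{cases}
\Pb(\chi^2_l>x)&\text{if } d<\rho(l),\\[1mm]
\frac12\Pb(\chi^2_l>x)+\frac12\Pb(\chi^2_{l-1}>x)&\text{if } d\geq\rho(l).
\end{cases}
\end{equation}
In particular $\df(l,d)=l$ in the first case and $\df(l,d)=l-\frac12$ in the
second.
\end{theorem}

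\noindent Let $q_{k,\alpha}$ denote the $(1-\alpha)$-quantile of $\chi^2_k$.
Since $q_{l-d,\alpha}=l-d+O(\sqrt l)$ for fixed $\alpha$, the next statement
follows at once.

\begin{corollary}\label{cormain}
Let $0<\alpha<1$. The smallest constant critical value with asymptotic size at
most $\alpha$ is the $(1-\alpha)$-quantile of the law in (\ref{exact}). The usual
test, which rejects when $T_n^\varphi>q_{l-d,\alpha}$, has asymptotic size larger
than $\alpha$ for all $l>d\geq1$. This size tends to $1$ when
$d/\sqrt l\to\infty$.
\end{corollary}

\begin{remark}
The laws used for the lower bound are Gaussian, and their expected Jacobian has
rank $d$ for every $n$. For each of them taken separately, $\theta$ is identified
and the $\chi^2_{l-d}$ limit holds. The theorem measures the lack of uniformity
of this limit. It also shows that no choice of the divergence reduces it.
\end{remark}

\subsection{Composite tests on the parameter and tests of rank}

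Theorem \ref{main} applies to the subvector test of Example \ref{exsub}, with $d$
equal to the dimension of the nuisance parameter. The critical value
$q_{l,\alpha}$ corresponds to projecting a confidence region for the whole
parameter. It is therefore the best constant when $d<\rho(l)$, and it is
conservative by half a degree of freedom otherwise. The proofs of the upper
bounds use (A.1) only through $\E G\in\mathcal{V}$. Hence (\ref{exact}) is also
the exact size of the Cragg--Donald test of the hypothesis that $\E G$ has rank
at most $d$.

\section{Instrumental variables with heteroskedastic errors}

\noindent When $G=ZW^T$, the matrices $A_j$ of Proposition \ref{geometry} are
symmetric. This excludes the least favourable configurations of Theorem
\ref{main}. Define
\begin{equation*}
U_l:=|z|^2-\max(z_1,z_2,0)^2,
\end{equation*}
the squared distance from $z$ to the union of two perpendicular half-lines.
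Conditioning on the signs of $z_1$ and $z_2$ gives
\begin{equation}\label{lawU}
\Pb(U_l>x)=\tfrac14\Pb(\chi^2_l>x)+\tfrac12\Pb(\chi^2_{l-1}>x)
+\tfrac14\Pb\big(\chi^2_{l-2}+\min(z_1^2,z_2^2)>x\big),
\end{equation}
where the two summands in the last term are independent. Since
$\E\max(z_1^2,z_2^2)=1+2/\pi$, we have
\begin{equation*}
\E U_l=l-\tfrac34-\tfrac1{2\pi}\approx l-0.909.
\end{equation*}

\begin{theorem}\label{ivupper}
For every $\varphi$ and all $x>0$, the following holds.
\begin{enumerate}
\item[(i)] For all $l>d\geq1$, $\ s^{\IV}(x)\leq\Pb(U_l>x)$.
\item[(ii)] For $l=2$ and $d=1$, $\ s^{\IV}(x)=\Pb(\chi^2_1>x)$.
\end{enumerate}
\end{theorem}

\noindent For $d=1$, the quantiles of (\ref{lawU}) are thus valid under any form
of heteroskedasticity and any strength of the instruments, and they are close to
the usual ones. The next theorem shows that this correction is needed, that it is
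sharp in mean for large $l$, and that the usual test breaks down when there are
many parameters.

\begin{theorem}\label{ivlower}\
\begin{enumerate}
\item[(i)] $\displaystyle\lim_{l\to\infty}\big(l-\df^{\IV}(l,1)\big)
=\tfrac34+\tfrac1{2\pi}$.
\item[(ii)] For every $\eta>0$ there is an integer $m$ such that, whenever
$l>md$,
\[
\df^{\IV}(l,d)\geq l-\big(\tfrac12+\eta\big)d-2.
\]
\item[(iii)] There is an integer $m$ such that
$s^{\IV}(q_{l-d,\alpha})\to1$ for each $\alpha\in(0,1)$, when $d\to\infty$ with
$l>md$ and $l=o(d^2)$.
\end{enumerate}
\end{theorem}

\begin{remark}
The lower bounds use simple designs. The instruments are the indicators of $l$
groups, and the errors are Gaussian with a covariance matrix that depends on the
group.
\end{remark}

\section{Numerical values and open questions}

\noindent Table \ref{tab} gives the asymptotic size of the usual test at nominal
level $0.05$. The entries are evaluated from (\ref{exact}) and Theorem
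\ref{ivupper}.

\begin{table}[h]
\begin{tabular}{||l||c|c|c|c|c|c|c||}
\hline\hline
$(l,d)$ & $(2,1)$ & $(3,1)$ & $(4,1)$ & $(3,2)$ & $(4,2)$ & $(4,3)$ & $(8,7)$\\
\hline
$s$ & $0.147$ & $0.081$ & $0.099$ & $0.213$ & $0.200$ & $0.428$ & $0.871$\\
$s^{\IV}$ & $0.050$ & $\leq0.058$ & $\leq0.057$ & & & & \\
\hline\hline
\end{tabular}
\vskip 0.3cm
\caption{Asymptotic size of the test with critical value $q_{l-d,0.05}$.}
\label{tab}
\end{table}

\noindent With one parameter, the distortion caused by heteroskedasticity is
small, while clustering can nearly triple the level.

We have not determined $s^{\IV}$ for $l\geq3$. For large $d$ and $l/d$, our
bounds place $l-\df^{\IV}(l,d)$ between $0.909$ and about $d/2$. We expect the
second value to be the right one, but we have no proof. All our lower bounds
concern critical values which depend only on $l$, $d$ and $\alpha$. They show
that a uniformly valid test based on $T_n^\varphi$ needs a data-dependent
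critical value if it is to use $l-d$ degrees of freedom under strong
identification.

\section{Proofs}

\subsection{Proof of Proposition \ref{transfer}}

Write $G_i:=G(X_i)$. Let $\overline G$ be their mean, let $\widehat\Sigma$ be the
centered empirical covariance matrix of the $\vect G_i$, and put
$Y_n:=\sqrt n\,\overline G$. It is enough to argue along subsequences on which
$\Sigma_n$ converges to some $\Sigma$, which is positive definite by (A.3). By
(A.2), $\vect(Y_n-M_n)$ converges in law to $\mathcal{N}(0,\Sigma)$, and in
probability
\begin{equation*}
\widehat\Sigma\to\Sigma,\qquad
\delta_n^2:=\frac{\max_i\|G_i-\overline G\|^2}{n\,\lambda_{\min}(\widehat\Sigma)}\to0 .
\end{equation*}

\textit{Step 1.} Fix a unit vector $b\in\R^{d+1}$. Let $g_i:=G_ib$, with mean
$\overline g$ and centered empirical covariance matrix $\widehat\Omega$, and put
$Q(b):=n\,\overline g^T\widehat\Omega^{-1}\overline g$. Let $T_n(b)$ be the
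infimum of $2\sum_i\varphi(1+u_i)$ under the constraints
\begin{equation}\label{constraints}
\sum_iu_i=0,\qquad\sum_i(1+u_i)g_i=0.
\end{equation}
The numbers $v_i:=-\overline g^T\widehat\Omega^{-1}(g_i-\overline g)$ satisfy
(\ref{constraints}), and $|v_i|\leq\delta_n\sqrt{Q(b)}$. Moreover
$\sum_iu_iv_i=Q(b)$ for every $u$ satisfying (\ref{constraints}); in particular
$\sum_iv_i^2=Q(b)$.

Let $\psi(y):=\sup_u\{uy-\varphi(1+u)\}$. Both $\varphi(1+y)$ and $\psi(y)$ are
equal to $y^2/2+o(y^2)$ as $y\to0$. Fix $K>0$. There is then a random
$\omega_n\to0$, not depending on $b$, such that both functions lie between
$(1-\omega_n)y^2/2$ and $(1+\omega_n)y^2/2$ for $|y|\leq\delta_n\sqrt K$. If
$Q(b)\leq K$, the choice $u=v$ gives $T_n(b)\leq(1+\omega_n)Q(b)$. For the
converse, put $t:=\min(1,\sqrt{K/Q(b)})$. The inequality
$\varphi(1+u_i)\geq tu_iv_i-\psi(tv_i)$ yields
\begin{equation*}
T_n(b)\geq2tQ(b)-(1+\omega_n)t^2Q(b)\geq(1-\omega_n)\min(Q(b),K).
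\end{equation*}
Hence $|\min(T_n(b),K)-\min(Q(b),K)|\leq\omega_nK$ for all $b$.

The statistic $T_n^\varphi$ is the infimum of $T_n(b)$ over the unit vectors with
$b_0\neq0$, and $Q$ is continuous on the sphere. Also $Q(b)$ is the squared
$\|\cdot\|_{\widehat\Sigma}$-distance from $Y_n$ to the subspace $\{X:Xb=0\}$,
and the union of these subspaces is $\mathcal{V}$. Therefore
\begin{equation*}
\min(T_n^\varphi,K)-\min\Big(\min_{X\in\mathcal{V}}\|Y_n-X\|^2_{\widehat\Sigma},K\Big)\to0
\quad\text{in probability.}
\end{equation*}

\textit{Step 2.} By Skorokhod's theorem we may assume that $\widehat\Sigma\to\Sigma$
and $Y_n-M_n-N_n\to0$ almost surely, where $N_n$ converges and
$\vect N_n\sim\mathcal{N}(0,\Sigma_n)$. The distance to $\mathcal{V}$ is
$1$-Lipschitz, and the ratio of the norms $\|\cdot\|_{\widehat\Sigma}$ and
$\|\cdot\|_{\Sigma_n}$ tends to $1$ uniformly. Since $M_n\in\mathcal{V}$, the
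distances from $Y_n$ and from $M_n+N_n$ to $\mathcal{V}$ remain bounded. It
follows that
\[
\min_{X\in\mathcal{V}}\|Y_n-X\|^2_{\widehat\Sigma}-
\min_{X\in\mathcal{V}}\|M_n+N_n-X\|^2_{\Sigma_n}\to0.
\]
Taking $K>x+\varepsilon$ ends the proof. \qed

\subsection{Proof of Proposition \ref{geometry}}

Put $Lv:=(v,A_1v,\ldots,A_dv)$, a matrix with $d+1$ columns. Then $v\in S(A,D)$
if and only if $Lv+(0,D)\in\mathcal{V}$.

\textit{Part (i).} The set $\mathcal{V}$ is invariant under multiplication by
invertible matrices on either side. So is $T(M,\Sigma)$, when $M$ and $\Sigma$
are transformed accordingly. A multiplication on the right reduces us to
$b=(1,0,\ldots,0)$. Let $Y_0,\ldots,Y_d$ be the columns of $Y$. After
multiplication on the left by $\Cov(Y_0)^{-1/2}$, the vector $z:=Y_0$ is standard
normal. These operations preserve the symmetry assumed in the statement.

Let $A_j:=\Cov(Y_j,z)$ and $D_j:=Y_j-A_jz$. Then $D$ is a nondegenerate Gaussian
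matrix independent of $z$, and $Y=Lz+(0,D)$. In the coordinates $(z,D)$ the
covariance matrix is block diagonal, so that $\|Lv\|_\Sigma=|v|$. For
$v\in S(A,D)$, the matrix $X:=Lv+(0,D)$ belongs to $\mathcal{V}$ and
$\|Y-X\|_\Sigma=|z-v|$. This proves (i).

\textit{Part (ii).} Let $M:=(0,D)$, and let $\Sigma_\sigma$ be the covariance
matrix of $Lz+\sigma(0,\xi)$, where $\sigma>0$ and $\xi$ is an independent
standard Gaussian $l\times d$ matrix. It is positive definite, and we can write
\begin{equation*}
T(M,\Sigma_\sigma)=\min\big\{|z-v|^2+\|\xi-y\|^2:\
M+Lv+\sigma(0,y)\in\mathcal{V}\big\}.
\end{equation*}
The point $(v,y)=(0,0)$ is feasible, so the minimizers stay bounded as
$\sigma\to0$. Since $\mathcal{V}$ is closed, every limit point has
$v\in S(A,D)$. Hence
\begin{equation}\label{liminf}
\liminf_{\sigma\to0}T(M,\Sigma_\sigma)\geq\dist^2(z,S(A,D)).
\end{equation}
For fixed $\sigma$, let $G$ be Gaussian with mean $M/\sqrt n$ and covariance
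matrix $\Sigma_\sigma$. These laws belong to one class $\mathcal{P}_\kappa$, with
$\theta=0$ in (A.1). Proposition \ref{transfer} gives
$s(x)\geq\Pb(T(M,\Sigma_\sigma)>x+\varepsilon)$. We let $\sigma\to0$, using
(\ref{liminf}) and Fatou's lemma, and then $\varepsilon\to0$.

Suppose now that the $A_j$ are diagonal. Let
$w_k:=(1,(A_1)_{kk},\ldots,(A_d)_{kk})^T$, and let $m_k^T$ be the $k$-th row of
$M$. Draw $k$ uniformly in $\{1,\ldots,l\}$ and put
\begin{equation*}
Z:=\sqrt l\,e_k,\qquad
W:=\zeta w_k+\sigma\binom{0}{\xi'}+\sqrt{l/n}\;m_k,
\end{equation*}
where $\zeta\in\R$ and $\xi'\in\R^d$ are standard normal and independent of each
other and of $k$. Then $G=ZW^T$ has mean $M/\sqrt n$, and its covariance matrix
tends to $\Sigma_\sigma$. The same argument bounds $s^{\IV}$ from below. \qed

\subsection{Proof of Theorem \ref{main}}

Put $B(b):=b_0I+\sum_jb_jA_j$ and $Db:=\sum_{j\geq1}b_jD_j$, so that the equation
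in (\ref{defS}) reads $B(b)v+Db=0$. We use two classical results.
\begin{enumerate}
\item[(R)] If $d<\rho(l)$, there are $A_1,\ldots,A_d$ such that
$B(b)^TB(b)=|b|^2I$ for all $b$ \citep{Radon1922}.
\item[(A)] If $B(b)$ is invertible for all $b\neq0$, then $d<\rho(l)$
\citep{Adams1962,ALP1965}.
\end{enumerate}

\textit{The case $d<\rho(l)$.} Since $0\in S(A,D)$, Propositions \ref{transfer}
and \ref{geometry}(i) give $s(x)\leq\Pb(\chi^2_l>x)$. For the converse, take $A$
as in (R) and $D_j:=\varepsilon e_j$. Every $v\in S(A,D)$ satisfies
$|b|\,|v|=|Db|\leq\varepsilon|b|$ for some $b\neq0$. So
$\dist(z,S(A,D))\geq|z|-\varepsilon$. We apply Proposition \ref{geometry}(ii) and
let $\varepsilon\to0$.

\textit{The case $d\geq\rho(l)$: lower bound.} Let $H:=\{te_l:t\geq0\}$. Then
$\dist^2(z,H)=|z|^2-\max(z_l,0)^2$ has the mixture law in (\ref{exact}). Take
$A_j:=-e_le_j^T$ and $D_j:=-\varepsilon e_j$. The equations defining $S(A,D)$ are
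\begin{equation*}
b_0v_j=\varepsilon b_j\ \ (j\leq d),\qquad b_0v_k=0\ \ (d<k<l),\qquad
b_0v_l=\sum_{j\leq d}b_jv_j .
\end{equation*}
The first group forces $b_0\neq0$. Hence $S(A,D)$ is the paraboloid
\[
\Big\{v:\ v_k=0\ \ (d<k<l),\quad\varepsilon v_l=v_1^2+\cdots+v_d^2\Big\}.
\]
As $\varepsilon\to0$, bounded sequences of points of these paraboloids accumulate
only in $H$. Thus $\liminf\dist(z,S(A,D))\geq\dist(z,H)$. Proposition
\ref{geometry}(ii) and Fatou's lemma give $s(x)\geq\Pb(\dist^2(z,H)>x)$.

\textit{The case $d\geq\rho(l)$: upper bound.} Fix any $A$ and $D$, and write
$S:=S(A,D)$. We first show that $S$ contains points of every norm. Let
$b^0:=(1,0,\ldots,0)$. By (A), $B(b^1)$ is singular for some $b^1\neq0$. This
vector is not a multiple of $b^0$, because $B(b^0)=I$. So $b^t:=(1-t)b^0+tb^1$
never vanishes on $[0,1]$. Let $t^*\in(0,1]$ be the first $t$ at which $B(b^t)$
is singular. The path
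\[
v(t):=-B(b^t)^{-1}Db^t,\qquad0\leq t<t^*,
\]
is continuous, lies in $S$ and starts at $0$. If it is unbounded, the claim
follows. Otherwise let $R:=\sup|v(t)|$. The path takes all norms in $[0,R)$, and
it has a limit point $v^*$ as $t\to t^*$, with $|v^*|\leq R$ and
$B(b^{t^*})v^*+Db^{t^*}=0$. The affine space $v^*+\ker B(b^{t^*})$ lies in $S$ and
has positive dimension. It contains points of every norm at least $R$, and the
claim is proved.

We now condition on $|z|$, so that $z$ is uniform on a sphere. If $|z|^2\leq x$,
both $\dist^2(z,S)$ and $\dist^2(z,H)$ are at most $x$. Otherwise put
$r:=(|z|^2-x)^{1/2}$. For a unit vector $e$,
\begin{equation}\label{cap}
|z-re|^2\leq x\iff\langle z,e\rangle\geq r.
\end{equation}
Choosing $e$ with $re\in S$, we obtain
\begin{equation*}
\Pb\big(\dist^2(z,S)\leq x\bigm||z|\big)\geq\Pb\big(z_l\geq r\bigm||z|\big)
=\Pb\big(\dist^2(z,H)\leq x\bigm||z|\big).
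\end{equation*}
In Proposition \ref{geometry}(i), $D$ is independent of $z$. Therefore
$\Pb(T(M,\Sigma)>x)\leq\Pb(\dist^2(z,H)>x)$ for all $M\in\mathcal{V}$ and all
$\Sigma$. Proposition \ref{transfer} and the continuity of the mixture law
complete the proof. \qed

\subsection{Proof of Theorem \ref{ivupper}}

Let $G=ZW^T$ and $\E Gb=0$. For all $b'$, the matrix
\[
\Cov(Gb',Gb)=\E\big[(W^Tb')(W^Tb)ZZ^T\big]
\]
is symmetric. We apply Proposition \ref{transfer} with $\Sigma_n=\Cov(\vect G)$,
and then Proposition \ref{geometry}(i). It remains to bound the law of
$\dist^2(z,S)$, where $S:=S(A,D)$, for symmetric $A_1$ and almost every $D$.

Choose orthonormal coordinates in which $A_1$ is diagonal, with entries
$a_1\leq\cdots\leq a_l$. For almost every $D$, the coordinates $\beta_k$ of $D_1$
are nonzero, and we may take them positive. Taking $b=(-t,1,0,\ldots,0)$ in
(\ref{defS}) shows that $S$ contains the curve
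\begin{equation*}
\gamma(t):=\Big(\frac{\beta_k}{t-a_k}\Big)_{1\leq k\leq l},\qquad
t\notin\{a_1,\ldots,a_l\}.
\end{equation*}
As before, we condition on $|z|^2=x+r^2$ with $r>0$. On each of the intervals
$(a_l,\infty)$ and $(-\infty,a_1)$, the norm $|\gamma|$ takes all positive values.
Choose $t_+>a_l$ and $t_-<a_1$ with $|\gamma(t_\pm)|=r$, and write
\[
\gamma(t_+)=ru,\qquad\gamma(t_-)=-rv.
\]
The unit vectors $u$ and $v$ have positive coordinates. By (\ref{cap}), the set
$N:=\{z:\dist^2(z,S)\leq x\}$ contains the two spherical caps
\[
C_+:=\{\langle z,u\rangle\geq r\},\qquad C_-:=\{\langle z,-v\rangle\geq r\}.
\]

\textit{Part (i).} The angle between $u$ and $-v$ is at least $\pi/2$. The measure
of $C_+\cup C_-$ is a nondecreasing function of this angle. Indeed, given the norm
of the projection of $z$ on a plane containing $u$ and $v$, the two caps become
arcs of the same length, which is less than $\pi$. Hence
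\begin{equation*}
\Pb\big(N\bigm||z|\big)\geq\Pb\big(\max(z_1,z_2)\geq r\bigm||z|\big)
=\Pb\big(U_l\leq x\bigm||z|\big),
\end{equation*}
which proves (i).

\textit{Part (ii).} Let $l=2$. The lower bound follows from Proposition
\ref{geometry}(ii) with $A_1=0$ and $D_1=e_1$. For the upper bound, we claim that
$N$ also contains $-(C_+\cap C_-)$. This set is disjoint from both caps. The claim
therefore gives
\[
\Pb\big(N\bigm||z|\big)\geq\Pb\big(C_+\bigm||z|\big)+\Pb\big(C_-\bigm||z|\big)
=\Pb\big(z_2^2\leq x\bigm||z|\big),
\]
as required.

If $a_1=a_2$, then $u=v$ and $C_+\cap C_-$ is empty. Let $a_1<a_2$, and suppose
that some $z\in-(C_+\cap C_-)$ is not in $N$. Then the rational function
\begin{equation*}
F(t):=|z-\gamma(t)|^2-x=r^2-2\langle z,\gamma(t)\rangle+|\gamma(t)|^2
\end{equation*}
is positive on the real line, away from its poles. So
$(t-a_1)^2(t-a_2)^2F(t)=|p(t)|^2$ for a complex quadratic polynomial $p$ with
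leading coefficient $r$. We expand $p(t)/((t-a_1)(t-a_2))$ in partial fractions
and compare the double poles. This gives complex numbers $\omega_1,\omega_2$ of
modulus one such that
\begin{equation*}
F(t)=|r+\omega_1\gamma_1(t)+\omega_2\gamma_2(t)|^2 .
\end{equation*}
Since $-z\in C_+\cap C_-$, we have $F(t_\pm)\geq4r^2$. Put
$c_k:=\operatorname{Re}\omega_k$ and
$\lambda:=\operatorname{Re}(\omega_1\overline{\omega_2})$. The two inequalities
become
\begin{equation*}
c_1u_1+c_2u_2\geq1-\lambda u_1u_2,\qquad-c_1v_1-c_2v_2\geq1-\lambda v_1v_2 .
\end{equation*}
Both right-hand sides are at least $h:=1-\max(\lambda,0)/2>0$. Hence $c_1$ and
$c_2$ have opposite signs, and $|c_1|>h$, $|c_2|>h$. It follows that $h<1$, so
that $h=1-\lambda/2$, and
\begin{equation*}
\lambda\leq c_1c_2+\sqrt{(1-c_1^2)(1-c_2^2)}<1-2h^2=-1+2\lambda-\lambda^2/2 .
\end{equation*}
This says that $(\lambda-1)^2+1<0$, a contradiction. \qed

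\subsection{Proof of Theorem \ref{ivlower}}

We shall use the identity
\begin{equation}\label{gain}
\dist^2(z,S)=|z|^2-\sup_{v\in S}\big\{2\langle z,v\rangle-|v|^2\big\}.
\end{equation}
The construction starts from a hyperbola close to two perpendicular lines. Many
small poles are added in order to move one of its branches far away.

For $N\geq2$, put $\varepsilon:=N^{-1/16}$ and $w:=N^{-3/4}$. For real
$t\notin\{0,1/N,\ldots,1\}$, define $\gamma(t)\in\R^{N+1}$ by
\begin{equation*}
\gamma_1(t):=\frac{\varepsilon}{t-1},\qquad\gamma_2(t):=-\frac{\varepsilon}{t},\qquad
\gamma_{2+j}(t):=\frac{w}{t-j/N}\quad(1\leq j<N),
\end{equation*}
and let $\gamma(\infty):=0$.

\begin{lemma}\label{barrier}
Let $z$ be standard normal in $\R^{N+1}$, let $y\geq0$, and put
\[
H_N(y):=\sup_t\big\{2\langle z,\gamma(t)\rangle-|\gamma(t)|^2-2y\gamma_2(t)\big\}.
\]
Then $\limsup_{N\to\infty}\E H_N(y)\leq\E\max(z_1,z_2-y,0)^2$.
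\end{lemma}

\begin{proof}
Let $z'$ and $\gamma'(t)$ denote the last $N-1$ coordinates of $z$ and of
$\gamma(t)$. Let $J$ be the maximum of $|I|^{-1/2}|\sum_{j\in I}z'_j|$ over all
intervals $I$ of indices. There are at most $N^2$ of them, so
$\E J^4=O(\log^2N)$. Let $\beta_1\geq\beta_2\geq\cdots\geq0$, and let
$z'_{(1)},z'_{(2)},\ldots$ be consecutive coordinates of $z'$, read in either
direction. Summation by parts gives
\begin{equation*}
\Big|\sum_i\beta_iz'_{(i)}\Big|\leq J\sum_i(\sqrt i-\sqrt{i-1})\beta_i
\leq J\sqrt{1+\log N}\;|\beta| .
\end{equation*}
The coordinates of $\gamma'(t)$ with $j/N<t$ have constant sign and monotone
absolute values, and so do those with $j/N>t$. Hence, for all $t$,
\begin{equation*}
|\langle z',\gamma'(t)\rangle|\leq\Lambda|\gamma'(t)|,\qquad
\Lambda:=J\sqrt{2(1+\log N)} .
\end{equation*}

Suppose first that $t$ is at distance at least $N^{-1/8}$ from $[0,1]$. Then
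$|\gamma'(t)|\leq N^{-1/8}$. One of $\gamma_1(t),\gamma_2(t)$ is nonnegative, and
the other lies in $[-\varepsilon,0]$. The expression in braces is therefore at
most
\begin{equation*}
\max(z_1,z_2-y,0)^2+2\varepsilon\big(|z_1|+|z_2-y|\big)+2\Lambda N^{-1/8}.
\end{equation*}

For all other $t$ we have $|\gamma(t)|\geq N^{1/16}$. If $t\notin[0,1]$, this
comes from $\gamma_1$ or $\gamma_2$. If $t\in[0,1]$, it comes from the nearest
pole, which is within $1/N$ of $t$ and has a residue of modulus at least $w$. Put
$\Lambda':=\Lambda+|z_1|+|z_2-y|$. The expression in braces is at most
\begin{equation*}
2\Lambda'|\gamma(t)|-|\gamma(t)|^2\leq
\Lambda'^2\,\mathbf{1}\{2\Lambda'>N^{1/16}\}\leq4N^{-1/8}\Lambda'^4 .
\end{equation*}
Since $\E\Lambda'^4=O(\log^4N)$, all the remainder terms tend to $0$ in mean.
\end{proof}

\textit{Part (i).} Theorem \ref{ivupper} gives $\df^{\IV}(l,1)\leq\E U_l$. For
$l\geq N+1$, let $A_1$ be diagonal with entries
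$(1,0,1/N,\ldots,(N-1)/N)$, and let $D_1:=(\varepsilon,-\varepsilon,w,\ldots,w)$,
both completed by zeros. The second equation in (\ref{defS}) is
$b_0v_2=\varepsilon b_1$, which forces $b_0\neq0$. So $S(A,D)$ consists of the
points $\gamma(-b_0/b_1)$, completed by zeros. Proposition \ref{geometry}(ii) and
(\ref{gain}) give $\df^{\IV}(l,1)\geq l-\E H_N(0)$, and Lemma \ref{barrier}
concludes.

\textit{Part (ii).} As $y\to\infty$, $\E\max(z_1,z_2-y,0)^2$ tends to $1/2$. By
Lemma \ref{barrier}, we can fix $y$ and $N$ such that $\E H_N(y)\leq1/2+\eta$. Let
$m:=N+1$ and $l>md$. Split the coordinates of $\R^l$ into $d$ blocks of size $m$,
one coordinate denoted by $*$, and the remaining ones. On block $k$, let $A_k$ and
$D_k$ be as in part (i). Elsewhere let them vanish, except that the coordinate $*$
of $D_k$ is $-y\varepsilon$. Again $b_0\neq0$. With $t_k:=-b_0/b_k$, a point $v$
of $S:=S(A,D)$ has $k$-th block $\gamma(t_k)$ and
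\[
v_*=y\sum_{k=1}^d\gamma_2(t_k),
\]
and its remaining coordinates are zero. Now
\begin{equation*}
2z_*v_*-v_*^2=(z_*+1)^2-2v_*-(v_*-z_*-1)^2\leq(z_*+1)^2-2y\sum_k\gamma_2(t_k).
\end{equation*}
The supremum in (\ref{gain}) is thus at most $(z_*+1)^2$ plus the sum of $d$
copies of $H_N(y)$. Hence
\begin{equation}\label{meanbound}
\E\dist^2(z,S)\geq l-2-\big(\tfrac12+\eta\big)d,
\end{equation}
and Proposition \ref{geometry}(ii) gives (ii).

\textit{Part (iii).} Take $\eta=1/4$ above, and put $R:=\dist(z,S)$. This is a
$1$-Lipschitz function of $z$, so its variance is at most $1$ by the Gaussian
Poincar\'e inequality. By (\ref{meanbound}),
\[
(\E R)^2\geq l-3-\tfrac34d,\qquad\text{while}\qquad
q_{l-d,\alpha}=l-d+O(\sqrt l).
\]
Since $\E R\leq\sqrt l$ and $d/\sqrt l\to\infty$, the difference
$\E R-\sqrt{q_{l-d,\alpha}}$ tends to $+\infty$. Chebyshev's inequality gives
$\Pb(R^2>q_{l-d,\alpha})\to1$, and Proposition \ref{geometry}(ii) completes the
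proof. \qed

\end{document}
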